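# A short proof of the lower bound for the Gromov width of coadjoint orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the coadjoint orbit through $\lambda$ of any compact connected Lie group contains an open symplectic ball whose capacity is the least positive value $r$ of $\lambda$ on a coroot. This contains Pabiniak's theorem for $U(n)$ and $SO(n)$ and removes its technical hypothesis. The big cell of the orbit is a graph over its tangent space, so by Pythagoras' theorem its Kähler potential is at least $r\log(1+|z|^2)$. One Moser flow turns this inequality into a ball.

## 1. Introduction

Let $K$ be a compact connected Lie group with maximal torus $T$. Let $\mathcal O_\lambda$ be the coadjoint orbit through $\lambda\in\mathfrak t^*\subset\mathfrak k^*$, and assume that it has dimension $2N>0$. It carries the Kostant–Kirillov form
$$\omega_\xi(A\cdot\xi,\,A'\cdot\xi)=-\xi([A,A']),\qquad A,A'\in\mathfrak k .$$
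As in [P], the circle is $\mathbb R/\mathbb Z$. Thus $H\in\mathfrak t$ acts on a vector of weight $\nu\in\mathfrak t^*$ by $2\pi i\,\nu(H)$, and coroots lie in $\mathfrak t$. Put
$$r(\lambda)=\min\{\lambda(\alpha^\vee):\ \alpha^\vee\text{ a coroot},\ \lambda(\alpha^\vee)>0\}.$$

The ball of capacity $a$ is $B(a)=\{z\in\mathbb C^N:\pi|z|^2<a\}$, with the form $\sum dx_k\wedge dy_k$. The Gromov width of a $2N$-dimensional symplectic manifold is the supremum of those $a$ for which $B(a)$ embeds in it symplectically. The overall sign of $\omega$ is immaterial here, since complex conjugation reverses the form on the ball.

**Theorem.** *For every $K$ and $\lambda$ as above, the open ball $B(r(\lambda))$ embeds symplectically in $(\mathcal O_\lambda,\omega)$. In particular, the Gromov width of $\mathcal O_\lambda$ is at least $r(\lambda)$.*

### Previous results

Karshon and Tolman conjectured that the width equals $r(\lambda)$. They [KT] and Lu [Lu] proved this for complex Grassmannians. Caviedes Castro [C], extending work of Zoghi, proved that the width is at most $r(\lambda)$ for every orbit of a compact simple group. The main results on the lower bound are the following.

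* Pabiniak [P] proved it for all orbits of $U(n)$, and for the orbits of $SO(2n)$ and $SO(2n+1)$ whose dominant point $(\lambda_1,\dots,\lambda_n)$ satisfies
$$(*)\qquad \lambda_n\ne\lambda_{n-1}\quad\text{or}\quad\lambda_n=0\quad\text{or}\quad\lambda_n\ge r(\lambda).$$
When $(*)$ fails she obtained the smaller bound $\lambda_n$. Her proof uses the Gelfand–Tsetlin system, the description of its image, the classification of noncompact toric manifolds, and a type-by-type study of polytopes.
* Fang, Littelmann and Pabiniak [FLP] gave a uniform proof for simple groups when $\lambda$ lies on a rational line. It uses Newton–Okounkov bodies and Kaveh's toric degenerations. They also showed that the supremum is attained if, in addition, $\lambda$ is regular and the type is not $G_2$, $F_4$ or $E_8$.
* Alekseev, Hoffman, Lane and Li [AHLL] proved it for regular orbits of simple groups, using Poisson–Lie groups, cluster coordinates and tropicalization.
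* Hoffman and Lane [HL], using stratified gradient Hamiltonian flows, reduced the remaining cases to an algebraic conjecture.

### What is new

The main contribution is the proof. It uses no integrable system, polytope, degeneration, blow-up or case distinction, and no earlier theorem about the Gromov width. Beyond differential forms and flows, it needs only textbook facts on compact groups [Kn, Chapters IV–V]. These are the basic structure theory, the existence of highest weight representations, and the connectedness of centralizers of tori.

The statement is also stronger than those above. It needs neither $(*)$, nor regularity, nor rationality, and it embeds the whole open ball. Together with the upper bound of [C], it gives the following.

**Corollary.** *For a compact connected simple group, every coadjoint orbit $\mathcal O_\lambda$ other than a point has Gromov width $r(\lambda)$, and the supremum is attained.*

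### Sources of the ideas

Lemma 1 combines Moser's method [M] with a form of the regularized maximum of plurisubharmonic functions [D, Lemma I.5.18]. Finding balls by modifying a Kähler form goes back to McDuff and Polterovich [MP], who used blow-ups. The principle that a potential of slower growth fits inside one of faster growth appears in work of Witt Nyström [W1, Theorem D], [W2], who also relates growth like $r\log(1+|z|^2)$ to Seshadri constants. Potentials on flag manifolds built from highest weight vectors are classical; see [AB].

What makes the present proof short is that the required growth is visible directly on a chart of the orbit itself (Proposition 3). No result of these papers is assumed below.

## 2. Two lemmas on Kähler potentials

Put $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$, so that $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A *Kähler potential* is a smooth real function $\varphi$ for which the $(1,1)$-form $dd^c\varphi$ is positive definite, and hence symplectic. For every smooth real function $h$, the form
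$$dh\wedge d^ch=\tfrac{i}{2\pi}\,\partial h\wedge\bar\partial h$$
is positive semidefinite. In an affine chart, the Fubini–Study form is $\omega_{FS}=dd^c\log(1+|z|^2)$.

**Lemma 1.** *Let $\varphi,\psi$ be Kähler potentials on $\mathbb C^N$ with $\varphi-\psi\to+\infty$ as $|z|\to\infty$. Then $(\mathbb C^N,dd^c\psi)$ embeds symplectically in $(\mathbb C^N,dd^c\varphi)$.*

*Proof.* Put $h=\varphi-\psi$. After adding a constant to $\varphi$, we may assume $h\ge1$. Choose a smooth nondecreasing function $\beta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $t\geq0$, define the closed form
$$
\begin{aligned}
\omega_t&=dd^c\psi+d\big(\beta(h-t)\,d^ch\big)\\
&=(1-\beta)\,dd^c\psi+\beta\,dd^c\varphi+\beta'\,dh\wedge d^ch ,
\end{aligned}
$$
where $\beta$ and $\beta'$ are evaluated at $h-t$. The second line shows that $\omega_t$ is positive definite and that $\omega_0=dd^c\varphi$.

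Define a vector field $Y_t$ by
$$\iota_{Y_t}\omega_t=\beta'(h-t)\,d^ch .$$
For $t\le s$ it is supported in the compact set $\{h\le s+1\}$. Its flow $f_t$, with $f_0=\mathrm{id}$, therefore exists for all $t\geq 0$ and consists of diffeomorphisms. We have
$$\frac{d}{dt}f_t^*\omega_t=f_t^*\big(d\iota_{Y_t}\omega_t+\partial_t\omega_t\big)=0 ,$$
so $(f_t^{-1})^*dd^c\varphi=\omega_t$.

On the open set $U_s=\{h<s\}$ we have $\omega_t=dd^c\psi$ and $Y_t=0$ for all $t\ge s$. A trajectory that is at a point of $U_s$ at time $s$ stays at that point, so $f_t^{-1}=f_s^{-1}$ on $U_s$ for $t\geq s$. The maps
$$f_s^{-1}:(U_s,dd^c\psi)\longrightarrow(\mathbb C^N,dd^c\varphi)$$
are thus symplectic embeddings that extend one another. The sets $U_s$ increase to $\mathbb C^N$, so the union of these maps is an injective symplectic local diffeomorphism defined on $\mathbb C^N$. This is the required embedding. ∎

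Next we describe the ball by a potential that grows slightly more slowly than $r\log(1+|z|^2)$.

**Lemma 2.** *Let $r>0$, $L=\log(1+|z|^2)$ and $\psi=r\big(L-\log(2+L)\big)$. Then $\psi$ is a Kähler potential, and $(\mathbb C^N,dd^c\psi)$ is symplectomorphic to $B(r)$.*

*Proof.* The form
$$dd^c\psi=r\,\frac{1+L}{2+L}\,\omega_{FS}+\frac{r}{(2+L)^2}\,dL\wedge d^cL$$
is positive definite. Write $\psi=u(|z|^2)$, so that $u'>0$, and put
$$\theta=\tfrac12\sum(x_k\,dy_k-y_k\,dx_k)=\pi\,d^c|z|^2,\qquad R(z)=\sqrt{u'(|z|^2)/\pi}\;z .$$
For any smooth real function $g$, the map $z\mapsto g(z)z$ pulls $\theta$ back to $g^2\theta$. Hence $R^*\theta=u'(|z|^2)\,d^c|z|^2=d^c\psi$. So $R$ pulls the standard form $d\theta$ back to $dd^c\psi$, and in particular $R$ is a local diffeomorphism.

Finally, $R$ preserves each ray from the origin, and
$$\pi|R(z)|^2=r\cdot\frac{|z|^2}{1+|z|^2}\cdot\frac{1+L}{2+L}$$
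increases strictly from $0$ towards $r$ as $|z|$ goes from $0$ to $\infty$. Thus $R$ is a bijection onto $B(r)$. ∎

## 3. A chart of the orbit

Write $r=r(\lambda)$.

**Proposition 3.** *An open subset of $(\mathcal O_\lambda,\omega)$ is symplectomorphic to $(\mathbb C^N,dd^c\varphi)$, where $\varphi$ is a Kähler potential satisfying*
$$\varphi(z)\ge r\log(1+|z|^2).$$

*Proof.* Restricting linear forms to $[\mathfrak k,\mathfrak k]$ changes neither the symplectic manifold $\mathcal O_\lambda$ nor the number $r$. We may therefore assume that $K$ is semisimple and simply connected.

Choose positive roots for which $\lambda$ is dominant, and write
$$\lambda=a_1\varpi_1+\dots+a_m\varpi_m,\qquad a_j>0,$$
with distinct fundamental weights $\varpi_j$. Each real number $a_j$ is the value of $\lambda$ on a simple coroot, so $a_j\ge r$. Let $V_j$ be the irreducible unitary representation of highest weight $\varpi_j$, and let $v_j$ be a unit highest weight vector. Hermitian products are linear in the first variable.

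Let $\mathfrak g=\mathfrak k\otimes\mathbb C$. Let $\mathfrak b$ be the positive Borel subalgebra and $\mathfrak n$ the sum of the negative root spaces. Then $\mathfrak g=\mathfrak k+\mathfrak b=\mathfrak n+\mathfrak b$.

**Step 1. The standard projective model.** Give $P=\prod_j\mathbb P(V_j)$ the Kähler form $\Omega=\sum_j a_j\,\omega_{FS,j}$. Put
$$o=([v_1],\dots,[v_m]),\qquad X=K\cdot o\subset P .$$
We recall why $(X,\Omega|_X)$ is the coadjoint orbit.

Since $\mathfrak b$ preserves each line $\mathbb Cv_j$,
$$T_oX=\mathfrak k\cdot o=\mathfrak g\cdot o=\mathfrak n\cdot o. \tag{1}$$
Translating by $K$ gives $T_xX=\mathfrak g\cdot x$ for every $x\in X$. So $X$ is a complex submanifold, and $\Omega|_X$ is symplectic. Also, the vector field of each $Z\in\mathfrak g$ is tangent to the compact submanifold $X$, so $e^Z$ preserves $X$.

Represent $x\in X$ by unit vectors $x_j\in V_j$, and define the $K$-equivariant map
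$$\mu:X\to\mathfrak k^*,\qquad \mu(x)(A)=\frac1{2\pi i}\sum_ja_j\langle Ax_j,x_j\rangle .$$
The vector $v_j$ has weight $\varpi_j$, and root vectors send it into $v_j^\perp$. Hence $\mu(o)=\lambda$ and $\mu(X)=\mathcal O_\lambda$. Elements $A,A'\in\mathfrak k$ act by skew-Hermitian operators, so
$$\Omega(A\cdot x,A'\cdot x)=\frac{i}{2\pi}\sum_ja_j\big(\langle Ax_j,A'x_j\rangle-\langle A'x_j,Ax_j\rangle\big)=-\mu(x)([A,A']).$$
(The components of $Ax_j$ and $A'x_j$ along $x_j$ are purely imaginary multiples of $x_j$, so they contribute nothing to the middle expression.)

Thus $\mu^*\omega=\Omega|_X$. Since this form is nondegenerate, $\mu$ is an immersion, and so the stabilizers $K_o\subset K_\lambda$ have the same dimension. The group $K_\lambda$ is the centralizer of a torus, hence connected. Therefore $K_o=K_\lambda$, and $\mu:X\to\mathcal O_\lambda$ is a symplectomorphism.

**Step 2. An affine chart of $P$.** In the orthogonal sum $V=\bigoplus_jV_j$, put $v=(v_1,\dots,v_m)$ and $E=\bigoplus_jv_j^\perp$. Identify $E$ with an open subset of $P$ by
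$$y=(y_1,\dots,y_m)\longmapsto([v_1+y_1],\dots,[v_m+y_m]).$$
On $E$ we have $\Omega=dd^c\Phi$, where $\Phi(y)=\sum_ja_j\log(1+|y_j|^2)$. Since $a_j\geq r$,
$$\Phi(y)\ \ge\ r\log\prod_j(1+|y_j|^2)\ \ge\ r\log(1+|y|^2). \tag{2}$$

For $Z\in\mathfrak n$, the vector $e^Zv-v$ lies in $E$, because $Z$ lowers weights. It is the coordinate of the point $e^Z\cdot o\in X$. By (1), the tangent space $T_oX$ is the subspace
$$W=\mathfrak n v\subset E ,$$
so $\dim_{\mathbb C}W=N$. Let $p:E\to W$ be the orthogonal projection.

**Step 3. $X$ contains a graph over all of $W$.** We construct a holomorphic map $\sigma:W\to E$ with values in $X$ and with $p\circ\sigma=\mathrm{id}$.

Say that a weight of $V_j$ has *depth* $d$ if it equals $\varpi_j$ minus a sum of $d$ simple roots. Depth gives an orthogonal decomposition $E=\bigoplus_{d\ge1}E_d$. Likewise $\mathfrak n=\bigoplus_{d\ge1}\mathfrak n_d$, where $\mathfrak n_d$ is the sum of the root spaces of height $-d$. The action of $\mathfrak n_d$ raises depth by $d$. Hence $W=\bigoplus_d W_d$ with $W_d=\mathfrak n_dv\subset E_d$, and $p(E_d)=W_d$.

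Choose complex linear maps $Z_d:W_d\to\mathfrak n_d$ with $Z_d(w_d)v=w_d$ for all $w_d\in W_d$. For $w=\sum_d w_d\in W$, put
$$\gamma(w)=\exp\Big(\sum_dZ_d(w_d)\Big)v-v\ \in\ X\cap E .$$
The component of $\gamma(w)$ of depth $d$ is
$$w_d+\sum_{k\ge2}\frac1{k!}\sum_{d_1+\dots+d_k=d}Z_{d_1}(w_{d_1})\cdots Z_{d_k}(w_{d_k})\,v .$$
All the indices $d_1,\dots,d_k$ in this finite sum are smaller than $d$. So the map $F=p\circ\gamma:W\to W$ is triangular:
$$F(w)_d=w_d+(\text{a polynomial in }w_1,\dots,w_{d-1}).$$
Solving successively for $w_1,w_2,\dots$ shows that $F$ has a polynomial inverse. Take $\sigma=\gamma\circ F^{-1}$.

**Step 4. Pythagoras.** Since $p\circ\sigma=\mathrm{id}$, the holomorphic map $\sigma:W\to X$ is an injective immersion. The dimensions agree, so it is an open embedding. The function $\varphi=\Phi\circ\sigma$ is a Kähler potential for $\sigma^*\Omega$.

As $z\in W$ is the orthogonal projection of $\sigma(z)$, we have $|\sigma(z)|\ge|z|$. Now (2) gives
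$$\varphi(z)\ge r\log(1+|z|^2).$$
Identifying $W$ unitarily with $\mathbb C^N$ completes the proof. ∎

**Proof of the Theorem.** Take $\varphi$ from Proposition 3 and $\psi$ from Lemma 2. Then
$$\varphi-\psi\ \ge\ r\log\big(2+\log(1+|z|^2)\big)\longrightarrow+\infty\qquad\text{as }|z|\to\infty .$$
Lemma 2, Lemma 1 and Proposition 3 give, in that order, the symplectic maps
$$B(r)\ \cong\ (\mathbb C^N,dd^c\psi)\ \hookrightarrow\ (\mathbb C^N,dd^c\varphi)\ \hookrightarrow\ (\mathcal O_\lambda,\omega).\qquad ∎$$

## 4. Two examples

These are illustrations and are not needed for the proof.

**Regular orbits of $U(3)$.** Let $\lambda_1>\lambda_2>\lambda_3$. The representations in Section 3 are $\mathbb C^3$ and $\Lambda^2\mathbb C^3$. Parametrize the big cell by the matrices
$$\begin{pmatrix}1&0&0\\ z_1&1&0\\ z_2&z_3&1\end{pmatrix}.$$
In these coordinates the potential is
$$(\lambda_1-\lambda_2)\log\big(1+|z_1|^2+|z_2|^2\big)+(\lambda_2-\lambda_3)\log\big(1+|z_3|^2+|z_1z_3-z_2|^2\big).$$
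Dropping the term $|z_1z_3-z_2|^2$ shows that it is at least $r\log(1+|z|^2)$, where $r=\min(\lambda_1-\lambda_2,\lambda_2-\lambda_3)$.

**Orbits that violate $(*)$.** If $(*)$ fails, then $\lambda_n<r(\lambda)$, so the Theorem strictly improves the bound $\lambda_n$ of [P]. For example, take $SO(5)$ and $\lambda=(a,a)$ with $a>0$. The positive values of $\lambda$ on coroots all equal $2a$. The Theorem gives the sharp bound $2a$, where [P] gives $a$.
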